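\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\C{\mathbb C}
\newcommand\F{\mathbb F}
\newcommand\D{\mathcal D}
\newcommand\Hab{\widehat{\Z[q]}}
\newcommand\tU{\tilde{\mathcal U}}
\newcommand\hU{\hat{\mathcal U}}
\newcommand\sL{\mathsf L}
\newcommand\sM{\mathsf M}
\newcommand\tr{\operatorname{tr}}
\newcommand\ord{\operatorname{ord}}
\newcommand\Hom{\operatorname{Hom}}

\begin{document}

\title[Polynomiality of quantum knot invariants]{Polynomiality of the
quantum invariants of knots in integral homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $3$-sphere is the only integral homology sphere in
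which the quantum $sl_N$ invariants of knots are Laurent polynomials, or
even rational functions, for all $N$. More precisely, a nontrivial
representation of the fundamental group in $SU(N)$ forces the $sl_N$
invariant of some knot to be irrational. For $N=2$, we obtain knots whose
Jones invariants are transcendental elements of Habiro's ring. Such knots
exist in every homology sphere which is toroidal, or is the result of a
nontrivial surgery on a nontrivial knot in the $3$-sphere.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Our aim is to determine the integral homology spheres in which the
quantum invariants of knots are polynomials. We show that there is only
one.

The question comes from Habiro's work. In \cite{H2} he constructed two
completions $\tU\subset\hU$ of an integral form of $U_v(sl_2)$. The
central elements of both are infinite sums $\sum_n z_n\sigma_n$, where
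the $\sigma_n$ are explicit polynomials in the Casimir element. The
scalars are Laurent polynomials for $\tU$, and lie in a cyclotomic
completion for $\hU$. A $0$-framed knot $K$ in an integral homology
sphere $M$ has a universal $sl_2$ invariant
\begin{equation}\label{eq:universal}
 J_{M,K}=\sum_{n\ge0}a_n(M,K)\sigma_n\in Z(\hU),
\end{equation}
with coefficients in
$\Hab=\varprojlim_n\Z[q]/((1-q)\cdots(1-q^n))$, see
\cite[Section 15]{H3}. If $M=S^3$, then $J_{M,K}$ lies in $Z(\tU)$, and
this is the basis of the construction of the unified
Witten-Reshetikhin-Turaev (WRT) invariant \cite{H3}, later extended to all
simple Lie algebras in \cite{HL}. One would like to know whether the
completion of the scalars is needed for every other $M$. See \cite{GL2}
for a discussion of why the Jones polynomial is a polynomial.

We formulate the problem for $sl_N$, $N\ge2$. For $r>N$, let
$\tau'_r(M,K)$ denote the $SU(N)$ WRT invariant \cite{Wi,RT} at
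$q=e^{2\pi i/r}$, where $K$ has framing $0$ and is colored by the vector
representation. We normalize it to be $1$ for the unknot in $S^3$. We
call $M$ {\em $N$-rational} if for each knot $K\subset M$ there is
$f_K\in\Q(q)$ such that
\[
 \tau'_r(M,K)=f_K(e^{2\pi i/r})
\]
for all but finitely many $r$. The sphere $S^3$ is $N$-rational, and in
this case $f_K\in\Z[q,q^{-1}]$ is the $sl_N$ specialization of the HOMFLY
polynomial.

\begin{theorem}\label{thm:main}
Let $M$ be an integral homology sphere. If there is a nontrivial
homomorphism $\pi_1M\to SU(N)$, then $M$ is not $N$-rational.
\end{theorem}

The homomorphism may be reducible, degenerate, or non-isolated. Hence we
can apply the theorem to homomorphisms with finite image, and we obtain
the following.

\begin{theorem}\label{thm:sphere}
For an integral homology sphere $M$, the following are equivalent.
\begin{enumerate}
\item $M$ is homeomorphic to $S^3$.
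\item For each $N\ge2$ and each knot $K\subset M$, the numbers
$\tau'_r(M,K)$, $r>N$, are the values at $q=e^{2\pi i/r}$ of an element of
$\Z[q,q^{-1}]$.
\item $M$ is $N$-rational for infinitely many $N$.
\end{enumerate}
\end{theorem}

For $N=2$, the numbers $\tau'_r(M,K)$ are the values of the {\em Jones
invariant} $V_{M,K}\in\Hab$, the scalar by which \eqref{eq:universal} acts
on the $2$-dimensional representation \cite{H3,GL2}.

\begin{theorem}\label{thm:jones}
Let $M$ be an integral homology sphere with a nontrivial homomorphism
$\pi_1M\to SU(2)$. Then there is a knot $K\subset M$ such that $V_{M,K}$
is transcendental over $\Q(q)$. In particular, $J_{M,K}\notin Z(\tU)$.
\end{theorem}

The hypothesis holds if $M$ is the result of $1/n$-surgery, $n\ne0$, on a
nontrivial knot in $S^3$ \cite{KM}, if $M$ contains an incompressible
torus \cite{LPZ}, if $M\ne S^3$ is Seifert fibered \cite{FS}, or if the
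Casson invariant of $M$ is nonzero. Whether it holds for all $M\ne S^3$ is
Problem 3.105(A) of \cite{Ki}. We do not settle this, and so we do not
prove Theorem \ref{thm:sphere} with $N=2$ alone. Nor do we show that $K$
can be taken to be the unknot, which would mean that the WRT invariants
of $M$ itself detect $S^3$ (cf.\ \cite[Problem 3.108]{Ki}).

For some families of manifolds, irrationality can be read off from
Witten's asymptotic expansion. This is known, for example, for Seifert
fibered homology spheres \cite{LZ,A+} and for most surgeries on the
figure-eight knot \cite{CM}. In general, the existence of such an
expansion is not enough, because one must also show that a degenerate
flat connection makes a contribution which is neither zero nor cancelled.
Lower bounds for the dimensions of skein modules, as in \cite{DKS}, do not
apply either, because the WRT invariants may see only a quotient of the
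skein module.

Our proof uses no asymptotic expansion. Take a Heegaard splitting
$M=H\cup H'$, and expand the vector of $H'$ according to the colors on the
meridians of $H$. A unitary representation of $\pi_1M$ puts at least a
negative power of $r$ of the mass on the colors of size
$n=r^{1-2\epsilon}$ or less. This remains true after we apply a cutoff
which vanishes to order about $n$ at the trivial representation. The mass
is a sum of squares, so there is no cancellation. On the other hand, each
square is, up to normalization, an invariant of a link in $M\#\bar M$. If
$M$ is $N$-rational, then it is the value of a rational function with a
zero of order about $n$ at $q=1$, and a Schwarz lemma shows that it is
exponentially small.

Several steps adapt known arguments. The estimate of the order of the
zero refines L\^e's proof of integrality at prime levels \cite{L2}.
Recursions for colored invariants in homology spheres were found, for
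$sl_2$, by Garoufalidis and L\^e \cite{GL2}. Proposition
\ref{prop:classical} is a quantitative $SU(N)$ form of a limit computed by
March\'e and Narimannejad \cite{MN}. The use of a Schwarz lemma and
interpolation is borrowed from transcendence theory.

The plan of the paper is the following. Section \ref{sec:inv} fixes
notation and collects the results which we quote. In Section
\ref{sec:div} we prove a divisibility property at roots of unity of prime
order. Sections \ref{sec:rational} and \ref{sec:growth} construct and
estimate the rational functions attached to colored links in $M\#\bar M$.
In Section \ref{sec:heegaard} we prove Theorems \ref{thm:main} and
\ref{thm:sphere}, assuming one estimate, which is proved in Section
\ref{sec:classical}. Section \ref{sec:sl2} treats $sl_2$.

\section{The quantum $sl_N$ invariants of links and $3$-manifolds}
\label{sec:inv}

We fix $N\ge2$ and set $G=SU(N)$. The letter $C$ denotes a sufficiently
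large constant, which may change from line to line. It may depend on $N$,
the manifolds, the links and the other fixed data, but not on $r$ or on
the colors.

\subsection{Base rings and weights}
Let $h$ be a complex variable, and set
\[
 q=e^h,\qquad v=e^{h/2},\qquad t=e^{h/2N}.
\]
We regard the elements of $\Q(t)$ as meromorphic functions of $h$. We
will use the grading
\begin{equation}\label{eq:grading}
 \Q(t)=\bigoplus_{b\in\Z/2N}t^b\,\Q(q).
\end{equation}
For $r>N$, set $h_r=2\pi i/r$ and $t_r=e^{h_r/2N}$.

Let $P\supset Q$ be the weight and root lattices, realized in the real
traceless diagonal matrices with the trace form. Let $\rho$ be half the
sum of the $\nu=N(N-1)/2$ positive roots, and $\theta$ the highest root.
For a tuple $\lambda$ of weights, $|\lambda|$ denotes the maximum of their
norms. For a dominant weight $\lambda$, let $V_\lambda$ be the
irreducible representation, $\chi_\lambda$ its character, and
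$\delta_\lambda$ its quantum dimension. For a tuple, $\delta_\lambda$ is
the product of the quantum dimensions. The vector representation is
denoted by $V$; its quantum dimension is
$[N]=(v^N-v^{-N})/(v-v^{-1})$. Set $\gamma_\lambda=e^{h(\lambda+\rho)}$.

\subsection{The link invariant $J_L$}\label{sec:J}
Links are framed and oriented. For a link $L\subset S^3$ colored by a
tuple $\lambda$ of dominant weights, let $J_L(\lambda)\in\Z[t,t^{-1}]$ be
the quantum $sl_N$ invariant, equal to $1$ for the empty link. By
multilinearity, a color may be any linear combination of characters, and
products of colors correspond to parallel copies. A $0$-framed meridian
with color $x$ around a strand colored by $\lambda$ multiplies the
invariant by $x(\gamma_\lambda^{\pm1})$, the sign depending on the
orientation.

We extend $J_L(\lambda)$ and $\delta_\lambda$ to all weights so that they
are antisymmetric in each $\lambda_i+\rho$ under the Weyl group. We need
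the following facts.

\smallskip\noindent
(J1) \cite{L1} If $(l_{ij})$ is the linking matrix, then
$J_L(\lambda)\in t^b\Z[q,q^{-1}]$, where
\[
 b=N\sum_{i,j}l_{ij}(\lambda_i,\lambda_j)
   +N\sum_i(l_{ii}+1)(2\rho,\lambda_i).
\]
The class of $b$ modulo $2N$ depends only on the colors modulo $Q$.

\smallskip\noindent
(J2) \cite{L1} At $h=h_r$, the product $\delta_\lambda J_L(\lambda)$ is
invariant under translation of each color by $rQ$. It vanishes if
$(\lambda_i+\rho,\alpha)\in r\Z$ for some $i$ and some root $\alpha$.

\smallskip\noindent
(J3) \cite{Dr}, \cite[Chapter XX]{Ka}, \cite{LM} Over $\C[[h]]$, the
ribbon category of finite rank free $U_h(sl_N)$-modules is equivalent to
the corresponding category of $sl_N$-modules with the
Knizhnik-Zamolodchikov braiding and associator. In particular, the
coefficient of $h^j$ in $J_L(\lambda)$ is the $sl_N$ weight of a linear
combination, independent of $\lambda$, of chord diagrams with $j$ chords.

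\smallskip\noindent
(J4) \cite{GL1} The function $J_L$ is holonomic in the sense of Section
\ref{sec:rec}. (The proof is by a state sum for the closure of a braid,
and applies to any number of components.)

\subsection{The WRT invariant $\tau_r$}
In this subsection and the next, $h=h_r$. Our references are
\cite{BK,Tu}. Let $\Lambda_r$ be the set of dominant weights with
$(\lambda,\theta)\le r-N$. Define $\D>0$ by
\begin{equation}\label{eq:D}
 \D^2=\sum_{\mu\in\Lambda_r}\delta_\mu^2
 =Nr^{N-1}\prod_{\alpha>0}
 \Bigl(2\sin\frac{\pi(\rho,\alpha)}r\Bigr)^{-2}.
\end{equation}
For $\lambda,\mu,\sigma\in\Lambda_r$ we have
$1\le\delta_\lambda\le\D\le r^C$ and
\begin{equation}\label{eq:orth}
 \delta_\mu\chi_\lambda(\gamma_\mu)=\delta_\lambda\chi_\mu(\gamma_\lambda),
 \qquad
 \sum_{\mu\in\Lambda_r}\overline{\chi_\mu(\gamma_\lambda)}\,
 \chi_\mu(\gamma_\sigma)=
 \begin{cases}\D^2\delta_\lambda^{-2}&(\lambda=\sigma),\\
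 0&(\lambda\ne\sigma).\end{cases}
\end{equation}

Let $W$ be the result of surgery on an $m$-component link $S\subset S^3$
whose linking matrix has signature $\operatorname{sign}S$. For a link $L$
in the complement of $S$, set
\begin{equation}\label{eq:tau}
 \tau_r(W,L;\lambda)=\omega^{-\operatorname{sign}S}\D^{-m}
 \sum_{\mu\in\Lambda_r^m}\delta_\mu J_{S\cup L}(\mu,\lambda).
\end{equation}
Here $\omega$ is the root of unity such that the sum equals
$\omega^{\pm1}\D$ when $S$ is the $\pm1$-framed unknot and $L$ is empty.
For colors in $\Lambda_r$, this is an invariant of $(W,L)$. We have
$\tau'_r(M,K)=\tau_r(M,K;V)/[N]$. If $r>C(1+|\lambda|)$, then (J2) implies
that the summand in \eqref{eq:tau} is $rQ$-periodic in each $\mu_i$, and
\begin{equation}\label{eq:periodic}
 \sum_{\mu\in\Lambda_r^m}\delta_\mu J_{S\cup L}(\mu,\lambda)
 =(N!)^{-m}\sum_{\mu\in(P/rQ)^m}\delta_\mu J_{S\cup L}(\mu,\lambda).
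\end{equation}

We call $S$ {\em admissible} if its linking matrix is diagonal with
entries $\pm1$. Every integral homology sphere is the result of surgery on
an admissible link. In this case \eqref{eq:D} and \eqref{eq:tau} give
\begin{equation}\label{eq:int}
 \tau_r(W,L;\lambda)\in\Z[t_r,1/Nr].
\end{equation}

\subsection{The Hilbert space of a surface}\label{sec:hilbert}
At $h=h_r$ the theory is unitary \cite{We}, so it assigns a finite
dimensional Hilbert space to a closed oriented surface $\Sigma$. A colored
link $L\subset\Sigma\times[-1,1]$ gives an operator $T_L$ on this space,
and stacking corresponds to composition. Let $T_c(x)$ be the operator of a
simple closed curve $c\subset\Sigma$ with the surface framing and color
$x$. These operators form a $*$-representation of the Verlinde algebra.
Hence there are orthogonal projections $\Pi_c(\lambda)$, with sum $1$,
such that
\begin{equation}\label{eq:spectral}
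 T_c(x)=\sum_{\lambda\in\Lambda_r}x(\gamma_\lambda)\Pi_c(\lambda).
\end{equation}
In particular, $\|T_c(x)\|\le\sup_G|x|$. Operators of disjoint curves
commute.

Let $H'$ be a handlebody of genus $g$ bounded by $\Sigma$, and let
\[
 Y=H'\cup(\Sigma\times[-1,1])\cup\bar H'\cong\#^g(S^1\times S^2)
\]
be its double. If $z$ is the vector of $H'$, normalized to have length
$1$, then
\begin{equation}\label{eq:double}
 \tau_r(Y,L)=\D^g\langle T_Lz,z\rangle.
\end{equation}

\section{Divisibility at roots of unity of prime order}\label{sec:div}

Define a class function $u\colon G\to[0,1]$ by
\[
 u=1-N^{-2}|{\tr}|^2.
\]
It vanishes exactly on the center of $G$. Its powers are linear
combinations of the $\chi_\lambda$ with $\lambda\in Q$. For a prime $p$,
let $\ord$ be a valuation of $\bar\Q$ above $p$, normalized by
$\ord(e^{2\pi i/p}-1)=1$. Thus $\ord p=p-1$.

\begin{proposition}\label{prop:div}
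Let $L$ be a link in an integral homology sphere $W$, and let $k\ge0$.
Color $k$ of its components by $u$, and the others by fixed dominant
weights. Then $\ord\tau_p(W,L)\ge k$ for all sufficiently large primes $p$.
\end{proposition}

\begin{proof}
Let $S$ be an admissible $m$-component surgery link for $W$, and set
$e=m(N-1)$. By \eqref{eq:D}, we have $\ord\D^m=e(p-1)/2-m\nu$. Set
$F(\mu)=N^{2k}\delta_\mu J_{S\cup L}$, where $S$ is colored by $\mu$. In
view of \eqref{eq:periodic}, it is enough to show, for each coset $X$ of
$Q^m$ in $P^m$, that
\begin{equation}\label{eq:coset}
 \ord\sum_{\mu\in X/pQ^m}F(\mu)\big|_{h=h_p}\ge e(p-1)/2-m\nu+k.
\end{equation}

The trace in $V_\mu$ of an element of $U(sl_N)$ of degree at most $a$
depends only on its projection to the center. It is therefore a polynomial
in $\mu$ of degree at most $\nu+a$, antisymmetric in $\mu+\rho$. A chord
diagram has weight $0$ if some component colored by $u$ carries fewer than
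two endpoints. Hence a diagram with $j$ chords and nonzero weight has at
most $2j-2k$ endpoints on $S$. Apply (J1) and (J3), regarding $\delta_\mu$
as the invariant of an unlink. We find an integer $b$ such that
\[
 t^{-b}F(\mu)=\sum_{j\ge0}F_j(\mu)(q-1)^j\qquad(\mu\in X),
\]
where the left-hand side is in $\Z[q,q^{-1}]$, and $F_j$ is an
integer-valued polynomial on $X\cong\Z^e$ of degree at most
$D_j=2m\nu+2j-2k$. At $h=h_p$, the series converges with respect to $\ord$
to the value of the left-hand side.

The polynomial $F_j$ is an integral linear combination of products
$\prod_{i=1}^e\binom{x_i}{a_i}$ with $\sum_i a_i\le D_j$. The sum
$\sum_{x=0}^{p-1}\binom xa=\binom p{a+1}$ is divisible by $p$ unless
$a=p-1$. Hence the sum of $F_j$ over $\{0,\dots,p-1\}^e$ has valuation at
least
\[
 \max(0,e(p-1)-D_j)\ge\tfrac12(e(p-1)-D_j)=e(p-1)/2-m\nu+k-j.
\]
This proves \eqref{eq:coset}.
\end{proof}

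\section{The rational functions $f_\lambda$}\label{sec:rational}

In this section and the next, $M$ is an $N$-rational integral homology
sphere, $W=M\#\bar M$, and $L$ is a fixed $l$-component link in $W$.
Reversing the orientation conjugates the invariants, so $\bar M$ is also
$N$-rational.

\subsection{Construction of $f_\lambda$}
Write $S^3$ as a union of two balls $B_1$ and $B_2$. Choose admissible
surgery links $S_1\subset B_1$ for $M$ and $S_2\subset B_2$ for $\bar M$,
and set $S=S_1\cup S_2$. We represent $L$ by a link in $S^3\setminus S$
transverse to $\partial B_1$. Each component of $L\cap B_i$ has linking
numbers with the components of $S_i$, an arc being closed up in
$\partial B_i$. By sliding $L$ over $S$, we arrange that all these numbers
are $0$.

\begin{proposition}\label{prop:f}
For each $\lambda\in P^l$ there is a unique $f_\lambda\in\Q(t)$ such that
\[
 \tau_r(W,L;\lambda)=f_\lambda(h_r)
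\]
for all sufficiently large $r$. It is homogeneous for the grading
\eqref{eq:grading}, of a degree $b(\lambda)$ which depends only on
$\lambda$ modulo $Q^l$.
\end{proposition}

\begin{proof}
Uniqueness is clear, and we may assume that $\lambda$ is dominant. We
claim that there are finitely many $c_i\in\Q(t)$ and $0$-framed knots
$K_i\subset B_1$, $K'_i\subset B_2$, having linking number $0$ with each
component of $S$, such that
\begin{equation}\label{eq:reduce}
 J_{S\cup L}(\mu,\mu',\lambda)
 =\sum_ic_i\,J_{S_1\cup K_i}(\mu,V)\,J_{S_2\cup K'_i}(\mu',V)
\end{equation}
for all colorings $\mu$ of $S_1$ and $\mu'$ of $S_2$.

Over $\Q(t)$, the endomorphism algebra $E_e$ of the quantum group module
$V^{\otimes e}$ is spanned by braids \cite{Ji}, and the quantum trace form
is nondegenerate on it. Each $V_{\lambda_i}$ is a summand of a tensor power
of $V$. Hence, by cabling and inserting braids, we may assume that all the
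colors of $L$ are $V$. Then $S\cup L$ is the closure of the product of two
$(e,e)$-tangles, one in each ball, with invariants $A_1,A_2\in E_e$. For
dual bases $(a_j)$ and $(a^j)$ of $E_e$, we have
\[
 \tr_q(A_1A_2)=\sum_j\tr_q(A_1a_j)\tr_q(A_2a^j).
\]
This reduces us to links contained in $B_1$ or $B_2$. If such a link has
two or more components, then the HOMFLY skein relation expresses it by two
links with one component fewer. The empty link is $[N]^{-1}$ times the
unknot, and a change of framing multiplies the invariant by a power of
$t$. All the linking numbers with $S$ remain $0$ throughout. This proves
the claim.

By (J1), the left-hand side of \eqref{eq:reduce} has degree of the form
$a(\mu,\mu')+b(\lambda)$, and each product
$J_{S_1\cup K_i}J_{S_2\cup K'_i}$ has degree $a(\mu,\mu')$. Hence we may
replace each $c_i$ by its part of degree $b(\lambda)$. By \eqref{eq:tau},
the function $f_\lambda=[N]^2\sum_ic_if_{K_i}f_{K'_i}$ has the required
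properties.
\end{proof}

We extend $f$ multilinearly to colors which are linear combinations of
characters.

\subsection{Zeros and poles of $f_\lambda$}

\begin{lemma}\label{lem:zero}
Each $f_\lambda$ is holomorphic at $h=0$. If one of the colors is replaced
by $u^k$, then the resulting function vanishes to order at least $k$ at
$h=0$.
\end{lemma}

\begin{proof}
In both cases the function is homogeneous, because $u^k$ involves only
weights in $Q$. If it is nonzero, write it as $t^b(q-1)^jf(q)$, where
$f\in\Q(q)$ has neither a zero nor a pole at $1$. For a large prime $p$,
its value at $h_p$ has valuation $j$. Now apply Proposition
\ref{prop:div}, replacing the component colored by $u^k$ with $k$ parallel
copies.
\end{proof}

\begin{lemma}\label{lem:pole}
If $f_\lambda$ has a pole at $h$, then $q=e^h$ is a root of unity.
\end{lemma}

\begin{proof}
Write $f_\lambda=t^bA(q)/B(q)$ with $A,B\in\Z[q]$ coprime. Suppose that $B$
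has a nonconstant irreducible factor $B_0$ whose roots are neither $0$ nor
roots of unity. For each large prime $p$, choose a root
$\xi\in\bar\F_p^\times$ of $B_0$. Then $A(\xi)\ne0$. The order $r$ of
$\xi$ is prime to $p$. It tends to infinity with $p$, because $B_0$ is
coprime to each $q^r-1$. There is a homomorphism
$\Z[t_r,1/Nr]\to\bar\F_p$ which sends $e^{h_r}$ to $\xi$. By
\eqref{eq:int}, we can apply it to the identity
$t^bA=B\,\tau_r(W,L;\lambda)$ at $h=h_r$. This gives $A(\xi)=0$, a
contradiction.
\end{proof}

\section{Growth of the functions $f_\lambda$}\label{sec:growth}

\subsection{Recursions}\label{sec:rec}
Let $\mathbb W_d$ be the $\Q(t)$-algebra generated by the operators
$\sL_i^{\pm1}$, $\sM_i^{\pm1}$ on functions $\Z^d\to\Q(t)$, where
\[
 (\sL_iF)(x)=F(x+e_i),\qquad(\sM_iF)(x)=t^{x_i}F(x).
\]
A finitely generated $\mathbb W_d$-module is {\em holonomic} if its
Gelfand-Kirillov dimension is at most $d$, and a function is holonomic if
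it generates a holonomic module. Holonomic functions are closed under
sums, products, integral affine substitutions, and extension by zero from
an orthant. If $\mathcal N$ is a holonomic $\mathbb W_d$-module, then
$\mathcal N/(\sL_d-1)\mathcal N$ is a holonomic $\mathbb W_{d-1}$-module.
See \cite{Sa,GL3}.

For an affine map $\lambda\colon\Z^d\to P^l$, we write
$f_x=f_{\lambda(x)}$ and $\tau_r(x)=\tau_r(W,L;\lambda(x))$.

\begin{lemma}\label{lem:rec}
If $d\ge1$, then there are $s\ge0$ and Laurent polynomials
$a_0,\dots,a_s$ in $d+1$ variables over $\Z$, with $a_0a_s\ne0$, such that
\begin{equation}\label{eq:rec}
 \sum_{j=0}^sa_j(t,t^{x_1},\dots,t^{x_d})\,f_{x+je_d}=0\qquad(x\in\Z^d).
\end{equation}
The numbers $\tau_r(x)$ satisfy the same relation at $t=t_r$ whenever
$r>C(1+|x|)$.
\end{lemma}

\begin{proof}
By (J4), the function $F(\mu,x)=\delta_\mu J_{S\cup L}(\mu,\lambda(x))$
generates a holonomic module $\mathcal N$. Let $\sL'_i$ be the shifts in
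the coordinates of $\mu\in P^m$. Then
$\mathcal N/\sum_i(\sL'_i-1)\mathcal N$ is a holonomic
$\mathbb W_d$-module. By counting dimensions, the class of $F$ is
annihilated by a nonzero polynomial in the $d+1$ operators
$\sM_1,\dots,\sM_d,\sL_d$. After clearing denominators and multiplying by a
power of $\sL_d$, we obtain
\[
 \sum_{j=0}^sa_j(t,\sM_1,\dots,\sM_d)\sL_d^jF=\sum_i(\sL'_i-1)A_iF,
\]
where $a_0a_s\ne0$, and the operators $A_i$ have coefficients in
$\Z[t,t^{-1}]$.

Let $t=t_r$ with $r>C(1+|x|)$. Since $t_r^{2Nr}=1$ and $2NrP\subset rQ$,
each $A_iF$ is $2NrP^m$-periodic in $\mu$. Hence the sum of the right-hand
side over $(P/2NrP)^m$ is $0$. By \eqref{eq:periodic}, this is the relation
for $\tau_r$. For fixed $x$, we conclude that \eqref{eq:rec} holds at
infinitely many values of $t$, and therefore identically.
\end{proof}

\subsection{An estimate near $h=0$}

\begin{proposition}\label{prop:growth}
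There is $C$ such that the following hold for $n\ge2$ and
$|\lambda|\le n$.
\begin{enumerate}
\item We have $\tau_r(W,L;\lambda)=f_\lambda(h_r)$ for all $r>Cn$.
\item On the disk $|h|\le1/(Cn)$, the function $f_\lambda$ is holomorphic
and $|f_\lambda|\le n^{Cn}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $m_R(f)$ denote the mean of $\log\max(1,|f|)$ on the circle $|h|=R$.
We will prove, by induction on $d$, that for each affine map
$\Z^d\to P^l$ there is $C$ such that for $|x|\le n$:
\begin{itemize}
\item[(a)] $f_x$ has no pole at which $t$ is a root of unity of order
greater than $Cn$;
\item[(b)] $\tau_r(x)=f_x(h_r)$ for $r>Cn$;
\item[(c)] $m_R(f_x)\le Cn\log(1/R)$ for $0<R\le1/(Cn)$.
\end{itemize}
This suffices. Indeed, (a) and Lemmas \ref{lem:zero} and \ref{lem:pole}
show that $f_\lambda$ is holomorphic on $|h|\le R=1/(Cn)$. By
subharmonicity, $\log|f_\lambda|\le3m_R(f_\lambda)$ on $|h|\le R/2$.

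For $d=0$ there is only one function, and the assertions follow from
Proposition \ref{prop:f} and Lemma \ref{lem:zero}. Let $d\ge1$. Write
$a_j[y]\in\Z[t,t^{-1}]$ for the coefficients of \eqref{eq:rec} at
$y\in\Z^d$. If $a_0[y]a_s[y]=0$, then two distinct monomials of $a_0$, or
of $a_s$, specialize to the same power of $t$. Such $y$ lie in a finite
union of affine hyperplanes. Let $E$ be the union of the translates of
these hyperplanes by $0,e_d,\dots,se_d$, together with the hyperplanes
$x_d=0,\dots,s$. By induction, (a), (b) and (c) hold on $E\cap\Z^d$.

Let $x\notin E$. The line $x+\Z e_d$ meets $E$ in at most $C$ points. We
reach $x$ in at most $n$ steps along this line, starting from its points
with $0\le x_d\le s$. At each step the new point lies in $E$, or else
\eqref{eq:rec} expresses the new value by the preceding $s$ values, after
division by a nonzero Laurent polynomial $a=a_s[y]$ or $a=a_0[y]$. This
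polynomial has at most $B$ terms, where $B$ is independent of $y$. Its
coefficients are bounded integers, and its exponents are at most $Cn$ in
absolute value.

By Mann's theorem \cite{Ma}, if a rational linear relation among at most
$B$ roots of unity has no vanishing proper subsum, then their ratios have
order dividing $B!$. Hence $a$ does not vanish at any root of unity of
order greater than $Cn$. This proves (a). It also proves (b), since
$\tau_r$ satisfies the same recursion.

By the Vandermonde determinant, the first nonzero Taylor coefficient of
$a$ at $h=0$ has order less than $B$. Its absolute value is at least
$1/((2N)^BB!)$. So Jensen's formula shows that the mean of $\log(1/|a|)$ on
$|h|=R$ is at most $C\log(1/R)$. On this circle we have
$\sum_j|a_j[y]|\le C$. Thus a step which uses \eqref{eq:rec} multiplies the
maximum of $1$ and of the absolute values obtained so far by at most
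$C/|a|$. Taking logarithms and means, and adding the contributions of the
points of $E$, we obtain (c).
\end{proof}

\section{The double of a Heegaard splitting}\label{sec:heegaard}

Let $M=H\cup_\Sigma H'$ be a Heegaard splitting of genus $g$ of an integral
homology sphere. Let $m_1,\dots,m_g\subset\Sigma$ bound a complete system
of meridian disks of $H$, and let $c\subset\Sigma$ be a simple closed
curve. We use the notation $Y$ and $z$ of Section \ref{sec:hilbert}. For
$\lambda\in\Lambda_r^g$, set $\Pi_\lambda=\prod_j\Pi_{m_j}(\lambda_j)$.
These are orthogonal projections with sum $1$.

\subsection{A link in $M\#\bar M$}
Perform surgery on $Y$ along the curves $m_j\times\{0\}$, with the surface
framing. This attaches a $2$-handle along each $m_j$ to each half of $Y$,
and then glues the two resulting boundary spheres. The result is therefore
$W=M\#\bar M$. Let $L\subset W$ consist of $0$-framed meridians of the $g$
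surgery curves and the two curves $c\times\{\pm\frac12\}$.

\begin{lemma}\label{lem:square}
Let $x$ be a real-valued linear combination of the $\chi_\mu$,
$\mu\in\Lambda_r$. With suitable orientations of the meridians, we have
\[
 |\tau_r(W,L;\lambda,x,x)|
 =\D^{2g}\delta_\lambda^{-1}\|\Pi_\lambda T_c(x)z\|^2
 \qquad(\lambda\in\Lambda_r^g).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:tau}, up to a root of unity, the surgery along $m_j$ amounts
to coloring $m_j$ by $\D^{-1}\sum_\mu\delta_\mu\chi_\mu$. The meridian
changes this color into
$\D^{-1}\sum_\mu\delta_\mu\overline{\chi_{\lambda_j}(\gamma_\mu)}\chi_\mu$.
By \eqref{eq:orth} and \eqref{eq:spectral}, the corresponding operator is
$\D\,\delta_{\lambda_j}^{-1}\Pi_{m_j}(\lambda_j)$. Since $T_c(x)$ is
self-adjoint, the assertion follows from \eqref{eq:double}.
\end{proof}

\subsection{An upper bound}
We fix $0<\epsilon<1/7$ and $\kappa>0$, and set
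\[
 n=\lfloor r^{1-2\epsilon}\rfloor,\qquad k=\lceil\kappa n\rceil.
\]

\begin{lemma}\label{lem:schwarz}
Let $A\ge1$. The following holds for all sufficiently large $r$. Suppose
that $\Phi$ is holomorphic on $|h|\le1/(An)$ with $|\Phi|\le r^{An}$,
vanishes to order at least $k$ at $0$, and satisfies $|\Phi(h_j)|\le j^A$
for all integers $j\ge2\pi An$. Then $|\Phi(h_r)|\le e^{-n}$.
\end{lemma}

\begin{proof}
Set $R=\lfloor r^{1-\epsilon}\rfloor$ and $B=R/(2\pi An)$. For large $r$ we
have $B-1\ge r^{\epsilon/2}\ge2$. The function
$\Phi_1(w)=w^{-k}\Phi(2\pi iw/R)$ is holomorphic on $|w|\le B$, and is
bounded by $r^{An}$ on the boundary.

Set $m=\lceil2A/\epsilon\rceil n$ and
$w_j=R/(R+j\lfloor R/m\rfloor)$ for $0\le j\le m$. Then
\[
 \tfrac12\le w_j\le1,\qquad|w_i-w_j|\ge\frac{|i-j|}{8m},\qquad
 |\Phi_1(w_j)|\le2^kr^A.
\]
Let $I$ be the polynomial of degree at most $m$ which agrees with $\Phi_1$
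at the $w_j$. For $w\in[0,1]$, Lagrange's formula gives
\[
 |I(w)|\le2^kr^A\sum_{j=0}^m\frac{(8m)^m}{j!\,(m-j)!}\le2^kr^A(16e)^m,
\]
and Hermite's formula gives
\[
 |\Phi_1(w)-I(w)|=\Bigl|\frac1{2\pi i}\int_{|\xi|=B}
 \frac{\Phi_1(\xi)}{\xi-w}\prod_{j=0}^m\frac{w-w_j}{\xi-w_j}\,d\xi\Bigr|
 \le\frac{r^{An}B}{(B-1)^{m+2}}\le1.
\]
Thus $|\Phi_1|\le e^{Cn}$ on $[0,1]$. Taking $w=R/r$, we obtain
$|\Phi(h_r)|\le r^{-\epsilon\kappa n}e^{Cn}\le e^{-n}$.
\end{proof}

\begin{proposition}\label{prop:upper}
Suppose that $M$ is $N$-rational and that $r$ is sufficiently large. Let
$x$ be a real polynomial in $u$ of degree at most $3n$, divisible by $u^k$,
with $\sup_G|x|\le1$. Then for $|\lambda|\le n$ we have
\[
 \|\Pi_\lambda T_c(x)z\|^2\le e^{-n}.
\]
\end{proposition}

\begin{proof}
Write $x=\sum_\mu x_\mu\chi_\mu$. Only weights with $|\mu|\le Cn$ occur,
and $|x_\mu|\le1$ by the orthonormality of characters. Apply Sections
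\ref{sec:rational} and \ref{sec:growth} to the link $L$, and set
\[
 \Phi=\sum_{\mu,\mu'}x_\mu x_{\mu'}f_{(\lambda,\mu,\mu')}.
\]
By Lemma \ref{lem:zero}, $\Phi$ vanishes to order at least $k$ at $0$. By
Proposition \ref{prop:growth}, it is holomorphic and bounded by $r^{Cn}$ on
$|h|\le1/(Cn)$, and $\Phi(h_j)=\tau_j(W,L;\lambda,x,x)$ for $j>Cn$. Lemma
\ref{lem:square}, applied with $j$ in place of $r$, gives
$|\Phi(h_j)|\le j^C$. Hence $|\Phi(h_r)|\le e^{-n}$ by Lemma
\ref{lem:schwarz}. Since $\delta_\lambda\le\D^{2g}$, another application of
Lemma \ref{lem:square} finishes the proof.
\end{proof}

\subsection{A lower bound}
In this subsection we do not assume that $M$ is $N$-rational. Let $d\psi$
be the Haar probability measure on $\Hom(\pi_1H',G)\cong G^g$. We postpone
the proof of the next result to Section \ref{sec:classical}.

\begin{proposition}\label{prop:classical}
For each link $L'=\bigcup_iL'_i$ in $\Sigma\times[-1,1]$ there is $C$ with
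the following property. If $d\ge2$, $r\ge d^C$, and $L'$ is colored by
dominant weights $\lambda$ with $|\lambda|\le d$, then
\[
 \Bigl|\langle T_{L'}z,z\rangle
 -\int\prod_i\chi_{\lambda_i}(\psi(L'_i))\,d\psi\Bigr|\le\frac{d^C}r.
\]
\end{proposition}

\begin{proposition}\label{prop:lower}
Suppose that $\varphi\colon\pi_1M\to G$ is a homomorphism such that
$\varphi(c)$ is not central. Then $\epsilon$ and $\kappa$ can be chosen so
that, for all sufficiently large $r$, there is $x$ as in Proposition
\ref{prop:upper} with
\[
 \sum_{|\lambda|\le n}\|\Pi_\lambda T_c(x)z\|^2\ge r^{-1}.
\]
\end{proposition}

\begin{proof}
Set $u_0=u(\varphi(c))>0$, $\kappa=u_0/4$, and
$d=\lfloor r^{5\epsilon}\rfloor\le n$. Define class functions $G\to[0,1]$
by
\[
 w=\frac12+\frac{\operatorname{Re}\tr}{2N},\qquad
 y=(1-(u-u_0)^2)^d,\qquad
 x=y\sum_{j=k}^n\binom nju^j(1-u)^{n-j}.
\]
Then $x$ satisfies the conditions of Proposition \ref{prop:upper}. Where
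$u\le u_0/2$, we have $y\le(1-u_0^2/4)^d$. Where $u\ge u_0/2$, the binomial
sum is at least $1-e^{-n/C}$ by Hoeffding's inequality. Hence
\begin{equation}\label{eq:xy}
 \|T_c(x)-T_c(y)\|\le e^{-d/C}.
\end{equation}

Set $A=\prod_jT_{m_j}(w^d)$. Each of $y$ and $w^d$ is a linear combination
of at most $d^C$ irreducible characters, with highest weights of norm at
most $Cd$ and coefficients of absolute value at most $1$. So Proposition
\ref{prop:classical} gives, for small $\epsilon$,
\[
 \Bigl|\langle T_c(y)AT_c(y)z,z\rangle-\int\Theta(\psi)^d\,d\psi\Bigr|
 \le\frac{d^C}r,
\]
where $C$ does not depend on $\epsilon$, and
\[
 \Theta(\psi)=\bigl(1-(u(\psi(c))-u_0)^2\bigr)^2\prod_jw(\psi(m_j)).
\]
The function $\Theta$ is smooth and takes values in $[0,1]$. It equals $1$
at the restriction of $\varphi$ to $\pi_1H'$, since $\varphi(m_j)=1$.
Integrating over a ball of radius $1/d$ about this point, we find
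$\int\Theta^d\,d\psi\ge d^{-g\dim G}/C$. We now fix $\epsilon$ so small that
these two estimates and \eqref{eq:xy} give
\begin{equation}\label{eq:mass}
 \langle AT_c(x)z,T_c(x)z\rangle\ge r^{-1/2}
\end{equation}
for large $r$.

The operator $A$ acts on the image of $\Pi_\lambda$ by the scalar
$\prod_jw(\gamma_{\lambda_j})^d\in[0,1]$. On the closed fundamental alcove,
the function $\xi\mapsto w(e^{2\pi i\xi})$ takes the value $1$ only at
$\xi=0$, where its Hessian is negative definite. Hence it is at most
$e^{-|\xi|^2/C}$. If $|\lambda|>n$, then the scalar is therefore at most
$\exp(-dn^2/Cr^2)$. Since $dn^2/r^2\sim r^\epsilon$ and
$\|T_c(x)z\|\le1$, the left-hand side of \eqref{eq:mass} is at most
\[
 \sum_{|\lambda|\le n}\|\Pi_\lambda T_c(x)z\|^2+\exp(-r^\epsilon/C).
\]
The assertion follows.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:sphere}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
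Let $\varphi\colon\pi_1M\to G$ be nontrivial. Since $\pi_1M$ is perfect,
the image of $\varphi$ is not central. The group $\pi_1\Sigma$ is generated
by simple closed curves and maps onto $\pi_1M$. Hence we can choose $c$ so
that $\varphi(c)$ is not central. If $M$ were $N$-rational, then
Propositions \ref{prop:upper} and \ref{prop:lower} would give
$r^{-1}\le n^Ce^{-n}$ for all large $r$. This is impossible, as
$n=\lfloor r^{1-2\epsilon}\rfloor$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By (J1), (1) implies (2), and clearly (2) implies (3). Suppose that $M$ is
not homeomorphic to $S^3$. By Perelman's geometrization theorem \cite{MT}
and by \cite{He}, the group $\pi_1M$ is nontrivial and residually finite.
It therefore has a nontrivial finite quotient $\Gamma$. Since $\Gamma$ is
perfect, its regular representation has determinant $1$. Adding trivial
summands, we obtain a nontrivial homomorphism $\pi_1M\to SU(N)$ for each
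$N\ge|\Gamma|$. By Theorem \ref{thm:main}, (3) fails.
\end{proof}

\section{Proof of Proposition \ref{prop:classical}}\label{sec:classical}

Present $Y$ by surgery on a $0$-framed unlink $U$ with $g$ components,
bounding disjoint disks transverse to $L'$. For a $g$-tuple $\sigma$ of
dominant weights, let $\Psi_\sigma\in\C[[h]]$ be the invariant of the
colored link $L'$, with the projection onto the $V_{\sigma_j}$-isotypic
part inserted on the strands through the $j$th disk for each $j$. We have
$\Psi_\sigma=0$ unless $|\sigma|\le Cd$. For a suitable orientation of $U$,
\begin{equation}\label{eq:isotypic}
 J_{U\cup L'}(\mu,\lambda)
 =\sum_\sigma\Psi_\sigma\prod_j\chi_{\mu_j}(\gamma_{\sigma_j}).
\end{equation}

We compute $\Psi_\sigma$ in the category of $sl_N$-modules of (J3), where
the isotypic projections are the classical ones. The link is a fixed
composition of braidings, associators, cups and caps. In the degree $j$
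part of the Knizhnik-Zamolodchikov associator, the sum of the absolute
values of the coefficients is at most $C^j$. Such a bound is preserved by
products, inverses, square roots and the doubling of strands. So it holds
for all these elementary pieces, and for their composition. Thus the
coefficient of $h^j$ in $\Psi_\sigma$ is the weight of a linear combination
of diagrams with $j$ chords, in which the absolute values of the
coefficients have sum at most $C^j$.

Give each $V_{\lambda_i}$ a $G$-invariant Hermitian norm. A chord is a sum
of $\dim G$ terms, each of which inserts two operators of norm at most
$Cd$. The projections have norm at most $1$, and the cups and caps have
norm at most $d^C$. Hence the coefficient of $h^j$ in $\Psi_\sigma$ is at
most $d^C(Cd^2)^j$ in absolute value. For $r\ge d^C$, it follows that all
the $\Psi_\sigma$ converge at $h_r$, that \eqref{eq:isotypic} holds there,
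and that
\begin{equation}\label{eq:Psi}
 |\Psi_0(h_r)-\Psi_0(0)|\le d^C/r.
\end{equation}

For such $r$, the $\sigma$ which occur in \eqref{eq:isotypic} lie in
$\Lambda_r^g$. Multiply \eqref{eq:isotypic} by
$\delta_\mu=\prod_j\chi_{\mu_j}(\gamma_0)$ and sum over
$\mu\in\Lambda_r^g$. By \eqref{eq:orth}, only $\sigma=0$ survives. So
\eqref{eq:tau} and \eqref{eq:double} give
$\langle T_{L'}z,z\rangle=\Psi_0(h_r)$. Finally, the projection onto the
invariant part of a representation of $G$ is the Haar average of the
action. Hence
\[
 \Psi_0(0)=\int\prod_i\chi_{\lambda_i}(\psi(L'_i))\,d\psi,
\]
and \eqref{eq:Psi} is the required estimate. \qed

\section{The Jones invariant and the ring $\Hab$}\label{sec:sl2}

Recall from \cite{H1} that the Taylor expansion at $q=1$ embeds $\Hab$ in
$\Z[[q-1]]$. We regard $\Hab$ and $\Q(q)$ as subrings of $\Q((q-1))$.

\begin{lemma}\label{lem:alg}
If $f\in\Hab$ is algebraic over $\Q(q)$, then $f\in\Q(q)$.
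\end{lemma}

\begin{proof}
Let $A\in\Z[q,y]$ be the minimal polynomial of $f$, with denominators
cleared. Since $\Q$ is algebraically closed in $\Q((q-1))$, the polynomial
$A$ is irreducible over $\bar\Q(q)$. Suppose that $\deg_yA>1$. Then its
Galois group over $\bar\Q(q)$ is transitive on the roots, and so has an
element without fixed points. By the Chebotarev theorem for function
fields, there are a prime $p$ and $\xi\in\F_p^\times$ such that $A(\xi,y)$
has no root in $\F_p$. But $\xi$ is a root of unity, so $q\mapsto\xi$
defines a homomorphism $\Hab\to\F_p$. The image of $f$ is a root of
$A(\xi,y)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jones}]
Suppose that $V_{M,K}$ is algebraic for each $K$. By Lemma \ref{lem:alg},
we have $BV_{M,K}=A$ in $\Hab$ for some $A,B\in\Z[q]$ with $B\ne0$.
Evaluating at $e^{2\pi i/r}$, we see that $M$ is $2$-rational. This
contradicts Theorem \ref{thm:main}. The last assertion follows because the
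elements of $Z(\tU)$ act on the $2$-dimensional representation by Laurent
polynomials in $v$ \cite[Theorem 1.1]{H2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A+} J. E. Andersen, L. Han, Y. Li, W. E. Misteg{\aa}rd, D. Sauzin
and S. Sun, {\em A proof of Witten's asymptotic expansion conjecture for
WRT invariants of Seifert fibered homology spheres}, arXiv:2510.10678.

\bibitem{BK} B. Bakalov and A. Kirillov, Jr., {\em Lectures on tensor
categories and modular functors}, Amer. Math. Soc., 2001.

\bibitem{CM} L. Charles and J. March\'e, {\em Knot state asymptotics II:
Witten conjecture and irreducible representations}, Publ. Math. Inst.
Hautes \'Etudes Sci. {\bf 121} (2015), 323--361.

\bibitem{DKS} R. Detcherry, E. Kalfagianni and A. S. Sikora, {\em Kauffman
bracket skein modules of small $3$-manifolds}, Adv. Math. {\bf 467} (2025).

\bibitem{Dr} V. G. Drinfeld, {\em On quasitriangular quasi-Hopf algebras
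and a group closely connected with $\mathrm{Gal}(\bar\Q/\Q)$}, Leningrad
Math. J. {\bf 2} (1991), 829--860.

\bibitem{FS} R. Fintushel and R. J. Stern, {\em Instanton homology of
Seifert fibred homology three spheres}, Proc. London Math. Soc. {\bf 61}
(1990), 109--137.

\bibitem{GL1} S. Garoufalidis and T. T. Q. L\^e, {\em The colored Jones
function is $q$-holonomic}, Geom. Topol. {\bf 9} (2005), 1253--1293.

\bibitem{GL2} S. Garoufalidis and T. T. Q. L\^e, {\em Is the Jones
polynomial of a knot really a polynomial?}, J. Knot Theory Ramifications
{\bf 15} (2006), 983--1000.

\bibitem{GL3} S. Garoufalidis and T. T. Q. L\^e, {\em A survey of
$q$-holonomic functions}, Enseign. Math. {\bf 62} (2016), 501--525.

\bibitem{H1} K. Habiro, {\em Cyclotomic completions of polynomial rings},
Publ. Res. Inst. Math. Sci. {\bf 40} (2004), 1127--1146.

\bibitem{H2} K. Habiro, {\em An integral form of the quantized enveloping
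algebra of $sl_2$ and its completions}, J. Pure Appl. Algebra {\bf 211}
(2007), 265--292.

\bibitem{H3} K. Habiro, {\em A unified Witten-Reshetikhin-Turaev invariant
for integral homology spheres}, Invent. Math. {\bf 171} (2008), 1--81.

\bibitem{HL} K. Habiro and T. T. Q. L\^e, {\em Unified quantum invariants
for integral homology spheres associated with simple Lie algebras}, Geom.
Topol. {\bf 20} (2016), 2687--2835.

\bibitem{He} J. Hempel, {\em Residual finiteness for $3$-manifolds}, in:
Combinatorial group theory and topology, Ann. of Math. Stud. 111, 1987,
379--396.

\bibitem{Ji} M. Jimbo, {\em A $q$-analogue of $U(gl(N+1))$, Hecke algebra,
and the Yang-Baxter equation}, Lett. Math. Phys. {\bf 11} (1986), 247--252.

\bibitem{Ka} C. Kassel, {\em Quantum groups}, Springer, 1995.

\bibitem{Ki} R. Kirby (ed.), {\em Problems in low-dimensional topology},
in: Geometric topology (Athens, GA, 1993), Amer. Math. Soc., 1997, 35--473.

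\bibitem{KM} P. B. Kronheimer and T. S. Mrowka, {\em Dehn surgery, the
fundamental group and $SU(2)$}, Math. Res. Lett. {\bf 11} (2004), 741--754.

\bibitem{LZ} R. Lawrence and D. Zagier, {\em Modular forms and quantum
invariants of $3$-manifolds}, Asian J. Math. {\bf 3} (1999), 93--107.

\bibitem{L1} T. T. Q. L\^e, {\em Integrality and symmetry of quantum link
invariants}, Duke Math. J. {\bf 102} (2000), 273--306.

\bibitem{L2} T. T. Q. L\^e, {\em Quantum invariants of $3$-manifolds:
integrality, splitting, and perturbative expansion}, Topology Appl.
{\bf 127} (2003), 125--152.

\bibitem{LM} T. T. Q. L\^e and J. Murakami, {\em The universal
Vassiliev-Kontsevich invariant for framed oriented links}, Compositio Math.
{\bf 102} (1996), 41--64.

\bibitem{LPZ} T. Lidman, J. Pinz\'on-Caicedo and R. Zentner, {\em Toroidal
integer homology three-spheres have irreducible $SU(2)$-representations},
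J. Topol. {\bf 16} (2023), 344--367.

\bibitem{Ma} H. B. Mann, {\em On linear relations between roots of unity},
Mathematika {\bf 12} (1965), 107--117.

\bibitem{MN} J. March\'e and M. Narimannejad, {\em Some asymptotics of
topological quantum field theory via skein theory}, Duke Math. J.
{\bf 141} (2008), 573--587.

\bibitem{MT} J. Morgan and G. Tian, {\em The geometrization conjecture},
Amer. Math. Soc., 2014.

\bibitem{RT} N. Reshetikhin and V. G. Turaev, {\em Invariants of
$3$-manifolds via link polynomials and quantum groups}, Invent. Math.
{\bf 103} (1991), 547--597.

\bibitem{Sa} C. Sabbah, {\em Syst\`emes holonomes d'\'equations aux
$q$-diff\'erences}, in: $D$-modules and microlocal geometry (Lisbon, 1990),
de Gruyter, 1993, 125--147.

\bibitem{Tu} V. G. Turaev, {\em Quantum invariants of knots and
$3$-manifolds}, de Gruyter, 1994.

\bibitem{We} H. Wenzl, {\em $C^*$ tensor categories from quantum groups},
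J. Amer. Math. Soc. {\bf 11} (1998), 261--282.

\bibitem{Wi} E. Witten, {\em Quantum field theory and the Jones
polynomial}, Comm. Math. Phys. {\bf 121} (1989), 351--399.

\end{thebibliography}

\end{document}
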